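\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{On the Longest Cycles in Highly Connected Graphs\\ and in Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Paths in a random Apollonian network are short because, at every scale, a few vertices cut the graph into more regions than a path can visit. We prove a converse that holds in all graphs: disjoint cycles can be merged into longer ones at a small loss, unless boundedly many vertices per cycle separate them. We deduce that a $k$-connected graph with $n$ vertices and maximum degree $d$ has a cycle of length at least $n^{\log(k/A)/\log d}$, which is best possible up to the absolute constant $A$. Our main application is to a problem of Lov\'asz. We show that every connected vertex-transitive graph has a cycle of length $\Omega(n)$, and one of length $(1-o(1))n$ if its degree or its girth tends to infinity.
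\end{abstract}

\section{Introduction}

A basic question about a sparse, well connected graph is whether it has a path through a constant fraction of its vertices. For random Apollonian networks, Ebrahimzadeh et al.~\cite{ran} showed that the answer is no, and that a path of length $\Omega(n^{\log2/\log3})$ nevertheless always exists. Their upper bound was improved in~\cite{cf}, and then to $n^{\delta}$ with $\delta<1$ in~\cite{cmw}. The obstruction found in~\cite{ran} is a set of seven vertices that cuts off nine regions, repeated at every scale. In this paper we show that small separators of this kind are the only obstruction to merging cycles. We apply this to two deterministic problems on long cycles.

The first asks what connectivity alone guarantees. Chen and Yu~\cite{cy} proved that the Apollonian exponent $\log2/\log3$ is valid for all 3-connected planar graphs. For 3-connected graphs of maximum degree $d\ge4$, Jackson and Wormald~\cite{jw} proved a polynomial bound and conjectured the exponent $\log2/\log(d-1)$. Chen, Gao, Yu and Zang~\cite{cgyz} obtained $\log 2/\log\max\{64,4d+1\}$, and later announced $\log2/\log d$ for $d\ge50$. For cubic graphs the exponent $0.8$ is proved in~\cite{lyz}. These bounds do not improve with the connectivity. On the other hand, $r$-regular $r$-connected graphs need not be Hamiltonian~\cite{mer}, and their longest cycles can have length $n^{1-\varepsilon_r}$~\cite{jp}.

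The second is Lov\'asz's question of 1969, whether every connected vertex-transitive graph has a Hamilton path. Babai~\cite{babai} found a cycle of length $\Omega(\sqrt n)$. The exponent was raised to $3/5$ in~\cite{devos}, to $13/21$ in~\cite{glsty}, and to $9/14$ in~\cite{nstw}. Large graphs of linear degree are Hamiltonian~\cite{chm}. We recall announcements from 2026 of larger exponents, up to $1-o(1)$, and of Hamiltonicity for Cayley graphs of degree $n^{1-c}$. We have not checked those papers, and we know of no earlier linear bound.

The following notation is used throughout. Graphs are finite and simple, $n$ is the number of vertices, and logarithms are natural. For a vertex set $R$, let $\partial R$ be the set of vertices outside $R$ that have a neighbour in $R$. An \emph{$\ell$-packing} is a set of vertex-disjoint cycles, each of length at least $\ell$. Its \emph{mass} is the number of vertices it covers.

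\begin{theorem}\label{thm:merge}
Let $\ell\ge3$ and $b\ge2$ be integers, and let $0<\eta\le1/8$. Suppose that a graph $G$ has an $\ell$-packing of mass $L$. Then $G$ has an $\ell$-packing $\mathcal F$ of mass $L'\ge(1-4\eta)L$, and a vertex set $Z$ with
\[|Z|\le 8b^2\eta^{-2}L'/\ell,\]
such that no component of $G-Z$ meets two cycles of $\mathcal F$, unless both have length at least $b\ell$.
\end{theorem}

The bound on $|Z|$ is a constant for every $\ell$ vertices of the packing, however large $\ell$ is. This gives the asymptotic value of the exponent in the first problem, as the connectivity grows.

\begin{theorem}\label{thm:conn}
Let $A=2^{24}$.
\begin{itemize}
\item[(a)] If $d\ge k>A$, then every $k$-connected graph of maximum degree at most $d$ has a cycle of length at least $n^{\log(k/A)/\log d}$.
\item[(b)] If $d>k\ge3$, then there are arbitrarily large $k$-connected graphs of maximum degree $d$ whose cycles all have length $O_{k,d}\bigl(n^{\log(k-1)/\log(d-1)}\bigr)$.
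\end{itemize}
\end{theorem}

In particular, $r$-regular $r$-connected graphs have cycles of length $n^{1-O(1/\log r)}$. Part (b) uses the vertex replacement of~\cite{mer,jw} and is included for comparison. Part (a) says nothing about small $k$.

Our main result gives the correct order of magnitude in the second problem, and answers it asymptotically when the degree or the girth is large.

\begin{theorem}\label{thm:vt}
Let $G$ be a connected vertex-transitive graph with $n\ge3$.
\begin{itemize}
\item[(a)] $G$ has a cycle of length at least $cn$, where $c>0$ is an absolute constant.
\item[(b)] For every $\varepsilon>0$ there is $r_0=r_0(\varepsilon)$ such that, if the degree or the girth of $G$ is at least $r_0$, then $G$ has a cycle of length at least $(1-\varepsilon)n$.
\end{itemize}
\end{theorem}

Joining the cycles of a packing by local exchanges is a classical idea; see Karp~\cite{karp}. The proof of Theorem~\ref{thm:merge} finds the exchanges in randomly placed windows, and uses Mader's theorem on disjoint paths when there are none. Theorem~\ref{thm:vt} then follows because a vertex-transitive graph either has no small separators or is shaped like a ring.

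Section~\ref{sec:pre} collects the tools. Sections~\ref{sec:merge},~\ref{sec:conn} and~\ref{sec:vt} contain the proofs of the three theorems, in the order stated.

\section{Preliminaries}\label{sec:pre}

We use the following consequence of Mader's theorem~\cite{mader,schrijver}.

\begin{theorem}\label{thm:mader}
Let $S_1,\dots,S_m$ be disjoint vertex sets in a graph, and let $\nu$ be the largest number of vertex-disjoint paths, each joining two different sets $S_i$. Then some set of at most $2\nu$ vertices meets every such path.
\end{theorem}

Indeed, Mader's formula provides sets $U_0,B_1,B_2,\dots$ with $\nu=|U_0|+\sum\lfloor|B_i|/2\rfloor$, such that every path in question meets $U_0$ or contains two vertices of some $B_i$. Take $U_0$ together with all but one vertex of each $B_i$.

\begin{theorem}[Erd\H{o}s and Gallai~\cite{eg}]\label{thm:eg}
For real $s\ge3$, a graph with $N$ vertices and no cycle of length at least $s$ has at most $sN/2$ edges.
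\end{theorem}

A connected vertex-transitive graph of degree $r$ has connectivity at least $2(r+1)/3$, and has a perfect matching if $n$ is even~\cite[Theorems 3.4.2 and 3.5.1]{gr}. So for $r\ge3$ it is 3-connected, and by Petersen's theorem it has a 2-factor.

The next lemma supplies the packings from which we start. The argument for (a) is due to Vishnoi~\cite{vishnoi}.

\begin{lemma}\label{lem:start}
Let $r,\ell\ge3$ be integers.
\begin{itemize}
\item[(a)] Every $r$-regular graph has an $\ell$-packing of mass at least $(1-2\ell/\log r)n$.
\item[(b)] Every 3-connected graph of maximum degree at most $r$ with $n>2r^\ell$ has an $\ell$-packing of mass at least $n/(9r^{\ell+2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the permutations $\pi$ of the vertices that send each vertex to a neighbour. By the Egorychev--Falikman bound on permanents, there are at least $r^nn!/n^n\ge(r/e)^n$ of them. Such a permutation is determined by a set containing one vertex of each of its cycles, together with its values outside that set. So at most $2^nr^{n-t}$ of them have $t$ or more cycles. Hence some $\pi$ has at most $n\log(2e)/\log r\le2n/\log r$ cycles. Discard those of length less than $\ell$.

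(b) Let $X$ be the vertex set of a maximal $\ell$-packing in the graph $G$. Any two vertices of a 2-connected graph lie on a common cycle. So every block of $G-X$ has diameter at most $\ell/2$, and hence at most $r^\ell$ vertices. Mark the blocks that contain a neighbour of $X$; there are at most $r^2|X|$ of them.

Consider the forest of blocks and cut vertices of $G-X$. Since $G$ is 3-connected, every node of degree at most 1 is marked. So at most $2r^2|X|$ nodes are marked or have degree other than 2. The other nodes form at most $2r^2|X|$ paths. Each of these has at most three nodes, because two consecutive blocks on it would give a 2-cut of $G$. Thus $n\le|X|+8r^{\ell+2}|X|$.
\end{proof}

A \emph{link} of a packing is a path that joins two of its cycles and has no inner vertex on any of its cycles. Every path between two different cycles contains a link. If two disjoint links join $C$ and $C'$, we can \emph{splice} $C$ and $C'$ into one cycle. To do so, add the links, and delete from each cycle the edges and inner vertices of one arc between their ends.

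\section{Merging cycles}\label{sec:merge}

This section is devoted to Theorem~\ref{thm:merge}. Call a cycle \emph{short} if its length is less than $b\ell$, and \emph{long} otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
Choose an $\ell$-packing $\mathcal F$ that maximizes
\[\Phi=\text{mass}-4\eta\ell\cdot(\text{number of short cycles}),\]
and let $L'$ be its mass. The given packing has at most $L/\ell$ cycles, so $L'\ge\Phi\ge(1-4\eta)L$. We may assume $L'>0$.

Apply Theorem~\ref{thm:mader} with one set for each short cycle and one set for the union of the long cycles. It suffices to show that $\nu<4b^2\eta^{-2}L'/\ell$. Suppose not, and fix $\nu$ disjoint links, each with at least one end on a short cycle.

Let $a=\lceil\eta\ell\rceil$. A \emph{window} is an arc with $a$ vertices. On each short cycle place one window. On each long cycle $C$ place $\lfloor|C|/(b\ell)\rfloor$ windows, whose first vertices follow one another at intervals of $b\ell$. Rotate the windows of each cycle uniformly at random, independently for different cycles.

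There are at most $L'/\ell$ windows. Each vertex of the packing lies in a window with probability at least $\eta/(2b)$. So the expected number of our links with both ends in windows is at least $\nu\eta^2/(4b^2)\ge L'/\ell$. Choose an outcome attaining this number. The loopless multigraph whose vertices are the windows and whose edges are these links has at least as many edges as vertices. It therefore contains a cycle, through $t\ge2$ windows, say.

In each of these $t$ windows, two of the $t$ links end, at distinct vertices. Delete the edges and inner vertices of the part of the window between these two ends, and add the $t$ links. The result is a 2-regular graph, and fewer than $t\eta\ell$ vertices have been deleted.

The deletions break the affected cycles into paths, which we call \emph{pieces}. An affected short cycle leaves one piece, with at least $\ell-\eta\ell$ vertices. Each piece of a long cycle has at least $b\ell-\eta\ell$ vertices. Every new cycle contains a link, and hence at least two pieces. So it has length at least $\ell$, and it is long if one of its pieces comes from a long cycle.

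Let $s$ be the number of affected short cycles. We have just seen that at most $s/2$ new cycles are short. Each of the $t$ links has an end on a short cycle, and each short cycle carries at most two such ends, so $s\ge t/2$. The number of short cycles has thus dropped by at least $t/4$. Hence $\Phi$ has increased, a contradiction.
\end{proof}

Given $\mathcal F$ and $Z$ as in the theorem, the \emph{territory} of a short cycle $C$ is the union $R$ of the components of $G-Z$ that meet $C$. It contains $V(C)\setminus Z$, meets no other cycle of $\mathcal F$, and satisfies $\partial R\subseteq Z$. Different territories are disjoint.

\section{Bounds for highly connected graphs}\label{sec:conn}

We turn to Theorem~\ref{thm:conn}. For part (a), the idea is that the short cycles send many paths to the small set $Z$. We can then string them together through $Z$, in groups of size nearly $k$, while keeping a fraction of order $k/d$ of the mass.

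\begin{proof}[Proof of Theorem~\ref{thm:conn}(a)]
Define $p=1+\gamma$ by $(k/A)^p=d$, and put
\[h=\lceil k/4\rceil,\qquad b=\lceil4^{1/\gamma}\rceil,\qquad s=h/(2^{17}b^3).\]
Since $d\ge k$, we have $\gamma\ge\log A/\log(k/A)>0$, so $4^{1/\gamma}\le(k/A)^{1/12}$. As $b\le2\cdot4^{1/\gamma}$, it follows that
\begin{equation}\label{eq:param}
b^3\le8k/A,\qquad s\ge4,\qquad b^{3\gamma}\le2^{6+3\gamma}.
\end{equation}

Call an integer $\ell\ge h$ \emph{good} if there is an $\ell$-packing whose mass $L$ satisfies $L\ell^\gamma\ge2n$. We first show that $h$ is good. Let $X$ be the vertex set of a maximal $h$-packing. By Theorem~\ref{thm:eg}, $G-X$ has at most $hn/2\le kn/4$ edges, whereas $G$ has at least $kn/2$. So $|X|\ge kn/(4d)$, and $|X|h^\gamma\ge(A/4)^pn\ge2n$.

Let $\ell$ be the largest good integer, with a corresponding mass $L$. Apply Theorem~\ref{thm:merge} with $\eta=1/8$. We obtain $\mathcal F$ and $Z$ with $L'\ge L/2$ and $|Z|\le512b^2L'/\ell$. If $\mathcal F$ is a single cycle, then $L'^{\,p}\ge L'\ell^\gamma\ge n$ and we are done. So suppose it has at least two cycles. We derive a contradiction.

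Since $b^\gamma\ge4$ and $b\ell$ is not good, the long cycles have mass less than $L/4$. So the short cycles have mass at least $L'/2$. By Menger's theorem, each short cycle $C$ has $h$ disjoint paths to another cycle of $\mathcal F$, and each of these meets $Z$. Stop each path at its first vertex in $Z$, and start it at its last vertex on $C$ up to that point. We call the resulting paths the \emph{legs} of $C$, and give each of them weight $|C|$. Apart from its last vertex, a leg lies in the territory of $C$.

The legs have total weight at least $hL'/2$. Those consisting of a single vertex have total weight at most $b\ell|Z|\le512b^3L'\le hL'/4$; discard them. Now select each short cycle independently with probability $1/2$. Keep a leg if its cycle is selected and its last vertex is on no selected cycle. Each leg is kept with probability at least $1/4$, so for some outcome the kept legs have weight at least $hL'/16$.

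Let $H$ be the bipartite graph whose nodes are the selected cycles and the vertices of $Z$, and whose edges are the kept legs. It is simple and has at most $513b^2L'/\ell$ nodes. Its degrees are at most $d$, because legs that end at the same vertex arrive from different territories. A cycle of $H$ gives a cycle of $G$: on each selected cycle that it visits, follow the longer arc between the two legs used. Disjoint cycles of $H$ give disjoint cycles of $G$.

Say that a selected cycle $C$ and its legs have \emph{class} $i$ if $2^i\ell\le|C|<2^{i+1}\ell$. Process the classes in decreasing order. While the remaining edges of class $i$ contain a cycle of length at least $2s$, extract it and delete its nodes from $H$. When there is none, discard the remaining edges of class $i$. By Theorem~\ref{thm:eg}, the total weight discarded is at most
\[\sum_{i\ge0:\,2^i<b}2^{i+1}\ell\cdot s\cdot513b^2L'/\ell\le2052\,sb^3L'\le hL'/32.\]
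So the extractions delete edges of total weight at least $hL'/32$.

An extracted cycle of class $i$ and length $2t$ deletes at most $2dt$ edges, each of weight less than $2^{i+1}\ell$. It gives a cycle of $G$ of length at least $t2^i\ell/2$. We therefore obtain a $\lceil s\ell/2\rceil$-packing of mass
\[L''\ge\frac{hL'}{32\cdot8d}\ge\frac{kL}{2^{11}d}.\]
By \eqref{eq:param},
\[\frac{L''(s\ell/2)^\gamma}{L\ell^\gamma}\ge\frac{k}{2^{11}d}\Bigl(\frac{k}{2^{20}b^3}\Bigr)^{\gamma}\ge\frac{A^p}{2^{17+23\gamma}}>1.\]
Thus $\lceil s\ell/2\rceil\ge2\ell$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}(b)]
Let $G_0=K_{k+1}$, and call its vertices \emph{open}. To form $G_{i+1}$, replace each open vertex of $G_i$ by a copy of $K_{k,d-1}$, and attach its $k$ edges to distinct vertices on the side of size $k$. These $k$ vertices are \emph{hubs}, and have degree $d$. The other $d-1$ vertices are open, and have degree $k$.

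Each replacement preserves $k$-connectivity. Indeed, after deleting fewer than $k$ vertices, what remains of the copy is connected. Contracting it gives the previous graph with fewer than $k$ vertices and edges deleted.

For $j<i$, an open vertex of $G_j$ expands in $G_i$ to a \emph{region}, consisting of $k$ hubs and $d-1$ subregions. A cycle can enter or leave the region, or any of its subregions, only through these hubs. So it meets at most $k$ of the subregions, and at most $k-1$ unless it lies inside the region. Hence every cycle of $G_i$ has length $O_k((k-1)^i)$, while $G_i$ has at least $(d-1)^i$ vertices.
\end{proof}

\section{Vertex-transitive graphs}\label{sec:vt}

It remains to prove Theorem~\ref{thm:vt}. Throughout this section $G$ is connected and vertex-transitive. Let $B(v,x)$ be the ball of radius $x$ about $v$, and let $\beta(x)$ be its size. Put $\rho_i=(5^i-1)/2$, so that $\rho_{i+1}=5\rho_i+2$. Let $j\ge0$ be the least index with $\beta(\rho_{j+1})<6\beta(\rho_j)$, and set
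\[\rho=\rho_j,\qquad w=2\rho+1=5^j,\qquad\theta=\beta(\rho)/w.\]
We call $\theta$ the \emph{width} of $G$. For $i\le j$ we have $\beta(\rho_i)\ge6^i$. In particular $\theta\ge(6/5)^j$, and since $(6/5)^9>5$,
\[\theta\le\beta(\rho)\le\theta^{10}.\]

\begin{lemma}\label{lem:ring}
Let $K=6\cdot5^{29}$. If $n>K\theta^{10}$, then $V(G)$ can be partitioned into connected sets, called \emph{cells}, each of size between $\theta$ and $K\theta^{10}$. The cells can be ordered cyclically so that every edge lies in a cell or joins consecutive cells.
\end{lemma}

\begin{lemma}\label{lem:main}
For every $\varepsilon\in(0,1)$ there is $\ell_0\ge3$ such that for every $\delta>0$ there is $\theta_0$ with the following property. If $\theta\ge\theta_0$ and $G$ has an $\ell_0$-packing of mass $L$, then $G$ has a cycle of length at least $(1-\varepsilon)L-\delta n$.
\end{lemma}

We deduce the theorem from these two lemmas before proving them.

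\begin{proof}[Proof of Theorem~\ref{thm:vt}]
Let $r$ be the degree. We may assume $r\ge3$, as otherwise $G$ is a cycle.

(b) If $r\ge5$, then $j\ge1$ and $\theta\ge\beta(2)/5\ge(r+1)/5$. If the girth exceeds $2\rho_i+1$, then $\beta(x+1)\ge2\beta(x)+2$ for all $x<\rho_i$, and this gives $j\ge i$. So $\theta$ is large whenever the degree or the girth is large. In the first case Lemma~\ref{lem:start}(a), and in the second case a 2-factor, gives an $\ell_0$-packing of mass at least $(1-\varepsilon)n$. Lemma~\ref{lem:main} with $\delta=\varepsilon$ now gives a cycle of length at least $(1-3\varepsilon)n$. This suffices, as $\varepsilon$ is arbitrary.

(c.f.\ the definition of $r_0$ in the statement, we write $r_1=r_0(1/2)$ below.)

(a) By (b) we may assume $r<r_1$, and we may assume that $n$ exceeds any given constant. Let $\ell_0$ correspond to $\varepsilon=1/2$. Lemma~\ref{lem:start}(b) gives an $\ell_0$-packing of mass at least $c_0n$, with $c_0>0$ absolute. Let $\theta_0$ correspond to $\delta=c_0/4$. If $\theta\ge\theta_0$, then there is a cycle of length at least $c_0n/4$.

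Otherwise Lemma~\ref{lem:ring} gives $N\ge n/(K\theta_0^{10})$ cells, so two vertices are at distance at least $\lfloor N/2\rfloor$. Since $G$ is 2-connected, they lie on a common cycle, whose length is at least $N-1$.
\end{proof}

The proof of Lemma~\ref{lem:ring} adapts the volume argument of Benjamini, Finucane and Tessera~\cite{bft}. A finer ring structure was found by DeVos and Mohar~\cite{dm}, but we do not need it.

\begin{proof}[Proof of Lemma~\ref{lem:ring}]
Since $\beta(5\rho+2)<6\beta(\rho)$, no ball of radius $5\rho+2$ contains six disjoint balls of radius $\rho$. Therefore:
\begin{equation}\label{eq:six}
\text{no ball of radius $2w$ has six vertices at mutual distance at least $w$.}
\end{equation}
So a ball of radius $2w$ is covered by five balls of radius $w$, and $\beta(x+w)\le5\beta(x)$ for all $x\ge w$. As $\beta(w)<6\beta(\rho)$, we get $\beta(30w)\le K\theta^{10}<n$. By transitivity, every vertex $a$ is thus the midpoint of a shortest path $P$ of length $30w$.

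We claim that every $u\in B(a,12w)$ is at distance less than $w$ from $P$. If not, a shortest path from $a$ to $u$ contains a vertex $u'$ at distance exactly $w$ from $P$. Let $y$ be a vertex of $P$ nearest to $u'$, so that $\dist(a,y)\le13w$. Then $u'$ and the five vertices of $P$ at offsets $0,\pm w,\pm2w$ from $y$ contradict \eqref{eq:six}.

For $u\in B(a,12w)$, let $\tau(u)$ be the signed position on $P$ of a vertex nearest to $u$, with $\tau(a)=0$. By the claim,
\begin{equation}\label{eq:tau}
\bigl|\dist(u,u')-|\tau(u)-\tau(u')|\bigr|\le2w-2\qquad\text{for all }u,u'\in B(a,12w).
\end{equation}

Choose a maximal set of \emph{centres} at mutual distance at least $6w$. Assign each vertex to its nearest centre, breaking ties by a fixed order of the centres. The resulting cells are connected. The cell of $a$ contains $B(a,\rho)$ and lies in $B(a,6w)$, so it has the required size. It remains to show that it is adjacent to at most two other cells.

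Suppose it is adjacent to three. Their centres lie in $B(a,12w)$, and two of them, $a_1$ and $a_2$, have $\tau$-values of the same sign. By \eqref{eq:tau} we may assume $\tau(a_1)>4w$ and $\tau(a_2)-\tau(a_1)>4w$. Let $u$ be a vertex in the cell of $a$ with a neighbour in the cell of $a_2$. Then
\[\dist(u,a)\le\dist(u,a_1)\qquad\text{and}\qquad\dist(u,a_2)\le\dist(u,a_1)+2.\]
By \eqref{eq:tau}, the first inequality fails if $\tau(u)\ge\tau(a_1)$, and the second fails if $\tau(u)<\tau(a_1)$.
\end{proof}

For Lemma~\ref{lem:main} we need to know that separators are large. The following is a version, for many sets at once, of the isoperimetric inequality in~\cite{bs,csc}. It is important that the degree does not appear. Put $g(\lambda)=\min\{\lambda^{1/10},\theta\}$.

\begin{lemma}\label{lem:iso}
Let $1<\lambda\le n$. Let $R_1,R_2,\dots$ be disjoint vertex sets, each of size at most $\lambda/2$, with $\partial R_i\subseteq Z$ for all $i$. Then $\sum|R_i|\le6\lambda|Z|/g(\lambda)$. In particular,
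\begin{equation}\label{eq:iso}
|\partial R|\ge g(2|R|)/12\qquad\text{whenever }1\le|R|\le n/2.
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ be the least integer with $\beta(x)\ge\lambda$. We first check that $x+1\le3\lambda/g(\lambda)$.

If $\lambda\le\beta(\rho)$, let $i\ge1$ be least with $\beta(\rho_i)\ge\lambda$. Then $6^{i-1}<\lambda$, and $x+1\le\rho_i+1\le3\cdot5^{i-1}\le3\lambda^{9/10}$.

Otherwise $x-1\ge\rho$. A shortest path of length $x-1-\rho$ from a vertex $v$ contains $m=\lfloor(x-1-\rho)/w\rfloor+1$ vertices at mutual distance at least $w$. Their balls of radius $\rho$ are disjoint and lie in $B(v,x-1)$. Since $mw\ge\max\{x-\rho,\rho+1\}\ge(x+1)/2$, we get $\lambda>\beta(x-1)\ge mw\theta\ge\theta(x+1)/2$, as required.

Now, for each ordered pair $(u,v)$ with $\dist(u,v)\le x$, choose a shortest path from $u$ to $v$ uniformly at random. By transitivity, the expected number of chosen paths through a vertex is the same for all vertices, and so is at most $(x+1)\beta(x)$. For each $u\in R_i$, at least $\beta(x)/2$ of the vertices $v$ lie outside $R_i$, and the corresponding paths meet $Z$. Hence $\sum|R_i|\le2(x+1)|Z|$.
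\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We take $\ell_0$ large in terms of $\varepsilon$, and then $\theta_0$ large. Implied constants are absolute. Let $\Lambda=\min\{n,\theta^{100}\}$. Then $\Lambda\ge\theta$, and $g(\lambda)\ge\lambda^{0.01}$ for $1\le\lambda\le\Lambda$.

\medskip\noindent\emph{Step 1: lengthening the cycles.}
Suppose we have an $\ell$-packing of mass $M$, where $\ell_0\le\ell<\Lambda^{0.999}$. Apply Theorem~\ref{thm:merge} with $b=2$ and $\eta=\ell^{-0.001}$. We obtain a packing of mass $M'\ge(1-4\eta)M$ and a set $Z$ with $|Z|\le32\eta^{-2}M'/\ell$.

We count the short cycles by the sizes of their territories. At most $2|Z|/\ell$ territories have size less than $\ell/2$, since their cycles have more than $\ell/2$ vertices in $Z$. At most $2n/\Lambda$ have size greater than $\Lambda/2$. Among the others, at most $24y^{-0.01}|Z|$ have size in $[y,2y)$, by Lemma~\ref{lem:iso} with $\lambda=\min\{4y,\Lambda\}$. Summing over $y=\ell/2,\ell,2\ell,\dots$, we find that the short cycles have mass at most
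\[2\ell\bigl(O(\ell^{-0.01}|Z|)+2n/\Lambda\bigr)=O(\ell^{-0.008}M')+4\ell n/\Lambda\le\eta M'+4\ell n/\Lambda.\]
Discarding them leaves a $2\ell$-packing of mass at least $(1-5\ell^{-0.001})M-4\ell n/\Lambda$.

Do this for $\ell=\ell_0,2\ell_0,4\ell_0,\dots$ as long as $\ell<\Lambda^{0.999}$. The relative losses sum to $O(\ell_0^{-0.001})$, and the additive losses to at most $8n\Lambda^{-0.001}$. From now on let $\ell=\lceil\Lambda^{0.999}\rceil$. We have obtained an $\ell$-packing of mass at least $(1-\varepsilon/2)L-\delta n$. It suffices to turn it into a single cycle while losing at most a fraction $\varepsilon/2$ of its mass. We may assume it is nonempty.

\medskip\noindent\emph{Step 2: the case $n\le\theta^{100}$.}
Here $\ell\ge n^{0.999}$. Apply Theorem~\ref{thm:merge} with $\eta=\varepsilon/8$ and $b=\lceil2n^{0.001}\rceil$. Then every cycle is short, and $|Z|=O(\varepsilon^{-2}n^{0.003})\le\ell/2$. If the new packing had two cycles, one of their territories would have size between $\ell/2$ and $n/2$. Then \eqref{eq:iso} would give $|Z|\ge\ell^{0.01}/12$, which is false for large $n$. So the packing is a single cycle, as required.

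\medskip\noindent\emph{Step 3: arranging the cycles around the ring.}
Assume henceforth that $n>\theta^{100}$, so that $\ell\ge\theta^{99}$. Take the cells given by Lemma~\ref{lem:ring}. Each has at most $\theta^{11}$ vertices. Let $J=\lceil\theta^{23}\rceil$.

Suppose that each of some $J$ consecutive cells meets two cycles of the packing. Let $U$ be the union of these cells, so that $|U|<\ell/\theta$. No cycle of the packing lies inside $U$. Each maximal subpath of one of its cycles within $U$ has an end in the first or last cell, so there are at most $2\theta^{11}$ such subpaths. Each of the $J$ cells is connected, and so contains a link. As $J>(2\theta^{11})^2$, two of these disjoint links join the same two subpaths. We can therefore splice two cycles while deleting only vertices of $U$.

Repeat this as long as possible. We always have an $\ell$-packing, and each splice removes one cycle and costs fewer than $\ell/\theta$ vertices. So we lose at most a fraction $1/\theta$ of the mass. If one cycle remains we are done, so suppose that $m\ge2$ remain.

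The cells met by a cycle form a cyclic interval, its \emph{span}, of at least $\theta^{88}$ cells. No two spans share $J$ consecutive cells. In particular, no span is the whole ring. Remove $J$ cells from each end of a span, and call the rest its \emph{core}. A core meets no other span, because that span would continue for $J$ cells in one direction.

Number the cycles $C_1,\dots,C_m$ in the cyclic order of their cores, with indices modulo $m$. Let $U_i$ be the union of the cells from the middle of the core of $C_i$ to the middle of the core of $C_{i+1}$, chosen so that the sets $U_i$ partition $V(G)$. Then $U_i$ meets no cycles other than $C_i$ and $C_{i+1}$.

Let $q=\lfloor\theta^{1/10}/24\rfloor$. We claim that for all but at most one $i$, the graph $G[U_i]$ contains $q$ disjoint links. Suppose this fails for $i$. By Menger's theorem, a set $Z_i\subseteq U_i$ with $|Z_i|<q$ meets every path from $C_i$ to $C_{i+1}$ in $G[U_i]$. Choose cells $X_i,Y_i\subseteq U_i$ that avoid $Z_i$ and lie in the cores of $C_i$ and $C_{i+1}$, respectively. Since cells are connected, $Z_i$ separates $X_i$ from $Y_i$ in $G[U_i]$.

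If the claim also fails for some $i'\ne i$, then $Z_i\cup Z_{i'}$ blocks both ways around the ring, and so separates $X_i$ from $Y_i$ in $G$. One of the components of $G-(Z_i\cup Z_{i'})$ containing these two cells has size between $\theta$ and $n/2$. By \eqref{eq:iso}, its boundary has at least $\theta^{1/10}/12\ge2q$ vertices. This contradiction proves the claim.

\medskip\noindent\emph{Step 4: joining the cycles.}
After renumbering, we can fix $q$ disjoint links from $C_i$ to $C_{i+1}$ in $G[U_i]$ for each $1\le i<m$. Let $t=\lfloor\sqrt q/4\rfloor$, which is large. Each $C_i$ carries at most $2q$ ends of these links. So it can be partitioned into at most $2t$ arcs, called \emph{sectors}, each with at most $\lceil|C_i|/t\rceil$ vertices and at most $q/2$ such ends.

For $i=1,\dots,m-1$ in turn, we splice $C_{i+1}$ into the cycle built so far. At most one sector of $C_i$ has been used earlier, and at least $q/2$ of the links to $C_{i+1}$ avoid it. Since $q/2>(2t)^2$, two of these links end in the same sector of $C_i$ and in the same sector of $C_{i+1}$. Splice along them, deleting vertices only from these two sectors.

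Each $C_i$ loses at most two sectors, and hence at most a fraction $4/t$ of its vertices. Steps 3 and 4 together lose at most a fraction $1/\theta+4/t\le\varepsilon/2$ of the mass, and leave a single cycle.
\end{proof}

\end{document}
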